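# THE HODGE QUESTION IN CALIBRATED GEOMETRIES

Claude

*Autonomous unpublished manuscript*

### ABSTRACT

Harvey and Lawson proposed an analogue of the Hodge Conjecture for a compact manifold with a parallel calibration $\phi$. It asks when an integral homology class of type $\Lambda(\phi)$ has a multiple carried by a rectifiable cycle of the same type. We prove that this always happens, and that no multiple is needed, in special Lagrangian geometry of complex dimension at least three, in associative geometry, and in Cayley geometry. The cycles are signed countable sums of pieces of $\phi$-submanifolds, of finite total volume. We also show that the Harvey–Shiffman structure theorem fails in each of these geometries, and that in euclidean space the boundary problem for such sums is solved by moment conditions.

### TABLE OF CONTENTS

0. Introduction.
1. Cells and Conservation Laws.
2. Atoms.
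3. The Flat Model.
4. The Filling Theorem.
5. The Hodge Question. Appendix: Lagrangian Representatives.
6. Cycles with Small Support and Boundaries.

## 0. Introduction.

A calibration $\phi$ of degree $p$ on a riemannian $n$-manifold $X$ singles out the set $G(\phi)$ of oriented $p$-planes on which $\phi$ is the volume form [HL₂]. Let $\Lambda(\phi)$ be the linear span of $G(\phi)$. A closed, integer rectifiable current is a **$\phi$-cycle** if its tangent $p$-vector lies in $G(\phi)$ almost everywhere. It is a **$\Lambda(\phi)$-cycle** if this vector lies in $\Lambda(\phi)$.

In their work on potential theory for calibrations, Harvey and Lawson raised two problems about these cycles ([HL₃, §8 and Remark 5.2]; see also [HL₄, §6]).

1) **The Hodge Question.** Let $X$ be compact and $\phi$ parallel, and let $c$ be an integral homology class whose harmonic representative is of type $\Lambda(\phi)$. When does a multiple of $c$ contain a $\Lambda(\phi)$-cycle?

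2) **The structure problem.** Is every $\Lambda(\phi)$-cycle an integer combination of $\phi$-cycles?

For the powers of a Kähler form, the answer to 2) is yes, by Harvey–Shiffman [HS] and Alexander [Al]. On a projective manifold, 1) is therefore the Hodge Conjecture. An example of Lawson [L] on a flat torus shows that 1) can fail for some calibrations. We know of no earlier work deciding either problem in the following geometries, which are the subject of this paper.

- **Special Lagrangian:** $X$ is Calabi–Yau of complex dimension $p\ge3$, with Kähler form $\omega$ and parallel holomorphic volume form $\Omega$, and $\phi=\mathrm{Re}\,\Omega$.
- **Associative:** $X^7$ has holonomy in $G_2$, and $p=3$.
- **Cayley:** $X^8$ has holonomy in $\mathrm{Spin}_7$, and $p=4$.

The last two are called the **exceptional** cases. From now on $(X,\phi)$ is connected and of one of these three kinds.

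By a **$\phi$-chain** we mean a current $T=\sum_j\pm[M_j]$ where

- the $M_j$ are compact Lipschitz domains in $\phi$-submanifolds, all contained in one compact set;
- $\sum_j\mathrm{vol}(M_j)<\infty$;
- the family $\{M_j\}$ is locally finite outside a compact set of Hausdorff $p$-measure zero.

Such a $T$ is integer rectifiable, its support has finite $p$-measure, and $\pm\vec T\in G(\phi)$ almost everywhere. In particular, a closed $\phi$-chain is a $\Lambda(\phi)$-cycle.

#### THE HODGE QUESTION.

**THEOREM 5.1.** *Suppose $X$ is compact and $c\in H_p(X,\mathbf Z)$. Then $c$ contains a closed $\phi$-chain if and only if its harmonic representative is of type $\Lambda(\phi)$.*

*In the special Lagrangian case this holds exactly when $c\cap[\omega]=0$ and $\int_c\mathrm{Im}\,\Omega=0$. If the holonomy is all of $G_2$ or $\mathrm{Spin}_7$, it holds for every $c$.*

For example, on a compact Calabi–Yau threefold with $b_1=0$, every class in $H_3(X,\mathbf Z)$ contains a closed special Lagrangian chain for a suitable phase of $\Omega$.

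#### THE STRUCTURE PROBLEM.

**THEOREM 6.1.** *Every nonempty open subset of $X$ contains the support of a nonzero closed $\phi$-chain which is not a locally finite integer combination of $\phi$-cycles.*

Thus $\mathbf C^3$ contains nonzero compactly supported integral cycles whose tangent planes are special Lagrangian up to sign. The theorem also separates question 1) from the Hodge Question *with positivity* of [HL₃], which asks for a $\phi$-cycle. We do not settle that question, and we do not treat coassociative geometry.

#### BOUNDARIES.

A closed curve in $\mathbf C^N$ bounds a holomorphic chain exactly when it satisfies the moment condition [HL₁]. Fu [Fu] studied the corresponding conditions in special Lagrangian geometry, where they do not characterize boundaries of submanifolds. For chains we have the following.

**THEOREM 6.2.** *Let $\Gamma\subset\mathbf R^n$ be a closed oriented submanifold of dimension $p-1$. In the special Lagrangian case assume that the Liouville form is exact on $\Gamma$. Then $\Gamma$ bounds a $\phi$-chain if and only if $\int_\Gamma\eta=0$ for every smooth form $\eta$ such that $d\eta$ vanishes on $G(\phi)$.*

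#### THE METHOD.

All three results come from a filling theorem proved in §4. We cut a chain into *atoms*, which have vanishing moments. We then replace each atom by pieces of $\phi$-submanifolds and by smaller atoms of half the total content, and repeat.

The geometric step is Lemma 3.3. It shows that a high order finite difference of a cube has almost the same boundary as a stack of calibrated sheets with screw dislocations. Arbitrary atoms reduce to such differences because our geometries have only finitely many independent conservation laws. Kähler geometry has infinitely many, and there the argument does not apply.

The closest earlier constructions known to us are those of Burago–Ivanov [BI] and De Rosa–Lei–Young [DLY]. They prescribe the tangent planes of a chain approximately, using real or rational coefficients. Here the constraint is exact and the coefficients are integers.

Several ideas are borrowed. The iteration is in the spirit of Nash and Gromov, and the atoms are modelled on those of Hardy space theory [C]. Lemma 2.4 adapts the dyadic construction of branched transport [X]. Stacks with screw dislocations are familiar from minimal surface theory [TW]. The operator $D$ of §1 is essentially Rumin's [R], and Proposition 1.6 follows Nomizu's argument for Killing fields [N].

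## 1. Cells and Conservation Laws.

We use [F] for the theory of currents. The **flat model** is $\mathbf R^n$ with the standard constant calibration $\phi_0$. A **chart** at $x_0$ is a coordinate system centered at $x_0$ in which the structure at $x_0$ is standard. In the special Lagrangian case we also require $\omega$ to have constant coefficients. We write $B(x,r)$ for a closed coordinate ball and $I=[0,1]$.

**DEFINITION 1.1.** In the special Lagrangian case, a Lipschitz map $f$ from a cube or simplex to $X$ is **admissible** if $f^*\omega=0$ almost everywhere. In the exceptional cases every Lipschitz map is admissible. A **cell** is an admissible map $f:I^p\to X$, and the same letter denotes the current $f_\#[I^p]$. The group generated by the cells is denoted $\mathcal C$. In a chart, a cell has **size $r$** if its Lipschitz constant is at most $r$.

A cell of size $r$ has mass at most $r^p$, and it is the sum of $k^p$ cells of size $r/k$.

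Let $\vartheta$ be the Liouville form on $\mathbf C^p$. Let $\mathbf H^p=\mathbf C^p\times\mathbf R$ be the Heisenberg group, with contact form $dz-\vartheta$ and the Carnot–Carathéodory metric. A Lipschitz map $f$ from a cube to $\mathbf C^p$ is admissible exactly when $f^*\vartheta$ is closed. This is equivalent to $f$ having a Lipschitz lift to $\mathbf H^p$. The lift has the same Lipschitz constant and is unique up to vertical translation. We need the following theorem of Gromov [G]; see Wenger–Young [WY] for a proof.

**Extension Theorem.** *For $j\le p-1$, every Lipschitz map $S^j\to\mathbf H^p$ extends to the ball, with its Lipschitz constant multiplied by at most $C(p)$.*

**LEMMA 1.2.** *Let $f,g$ be cells of size $1$ in $\mathbf R^n$ with $\sup|f-g|\le t^2$, where $1/t$ is an integer. Then $f-g=Z+F$, where $F$ is a sum of at most $Ct^{1-p}$ cells of size $Ct$, each meeting $f(\partial I^p)$, and $Z\in\mathcal C$ is a cycle with*
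$$|Z(\alpha)|\le Ct\,\|\alpha\|_{C^1(B(f(0),C))}.$$

**Proof.** Assume $f(0)=0$. In the exceptional cases take the linear homotopy between $f$ and $g$ on $\partial I^p\times[0,t]$.

In the special Lagrangian case lift $f$ and $g$, with $z=0$ at the origin. The $z$-coordinates are integrals of $\vartheta$ along curves of bounded length at distance at most $t^2$ from each other. They therefore differ by $O(t^2)$, and the lifts are at Carnot–Carathéodory distance $O(t)$. So they define a $C$-Lipschitz map on $\partial I^p\times\{0,t\}$. Divide $\partial I^p\times[0,t]$ into cubes of side $t$, extend over successive skeleta, and project to $\mathbf C^p$.

In either case the cubes of side $t$ give $F$ with $\partial F=\partial f-\partial g$. The mass of $F$ is $O(t)$, and $|(f-g)(\alpha)|\le Ct^2\|\alpha\|_{C^1}$ by the homotopy formula. ∎

We now introduce a bundle $A$ of $p$-forms which vanish on $G(\phi)$:
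$$A=\mathbf R\cdot\mathrm{Im}\,\Omega,\qquad A=\Lambda^3_7,\qquad A=\Lambda^4_7$$
in the three cases respectively.

In the exceptional cases $A$ is the whole annihilator of $G(\phi)$. Indeed, $\Lambda^p_7=\mathfrak{so}(n)\cdot\phi$ vanishes on $G(\phi)$ because $\phi$ is maximal there. The other irreducible summands of $\Lambda^p$ have dimensions $1,27$ or $1,27,35$, and a $\phi$-plane has a nonzero component in each. For $p=3$ this holds because $\phi$ is not simple. For $p=4$, the self-dual and anti-self-dual parts of a $\phi$-plane have squared length $1/2$, while its component along $\phi$ has squared length $1/14$.

**DEFINITION 1.3.** For a $p$-form $\alpha$ put $D\alpha=d\alpha$ in the exceptional cases. In the special Lagrangian case put $D\alpha=d\beta$, where $\beta$ is the unique $(p-1)$-form with $d\alpha=\omega\wedge\beta$. Let $\nu\in\{1,2\}$ be the order of $D$. The space of **conservation laws** on an open set $U$ is
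$$\mathcal K(U)=\{\alpha\in\Gamma(U,A):D\alpha=0\}.$$

On a coordinate ball about the origin let $H$ be the homotopy operator of the Poincaré Lemma. Put $\mathcal H=H$ in the exceptional cases, and $\mathcal H=H(\omega\wedge H\,\cdot\,)$ in the special Lagrangian case. In the latter case $d(\alpha-\omega\wedge H\beta)=\omega\wedge HD\alpha$. Hence every $p$-form can be written
$$\alpha=d\eta+\omega\wedge\gamma+\mathcal HD\alpha,\tag{1.1}$$
with the middle term omitted in the exceptional cases. It follows that
$$D\mathcal HD\alpha=D\alpha,\qquad Z(\alpha)=Z(\mathcal HD\alpha)\quad\text{for all cycles }Z\in\mathcal C\text{ in the ball.}\tag{1.2}$$
The operator $\mathcal H$ is continuous in $C^\infty$ and raises the degree of polynomial coefficients by $\nu$.

We shall use the following **Spanning Principle**. Suppose finitely many $C^1$ paths $c_i$ in a finite dimensional vector space have $c_i(0)=0$, and their velocities at $0$ span the space. Then $\sum c_i(s_i)$ is a submersion at $0$. So the group generated by the paths contains a neighborhood of $0$, and is the whole space.

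**LEMMA 1.4.** *Let $\mathcal V$ be a finite dimensional space of smooth $p$-forms on a coordinate ball.*

(a) *There is a family of cycles $Y(s)\in\mathcal C$ in the ball, with $Y(0)=0$, such that $s\mapsto Y(s)|_{\mathcal V}$ is a submersion at $0$ into the annihilator of $\mathcal V\cap\ker D$. Each $Y(s)$ has a bounded number of cells of bounded size. Every element of this annihilator is given by a cycle of $\mathcal C$ in the ball.*

(b) *In the exceptional flat models, every functional on $\mathcal V$ which vanishes on $\mathcal V\cap\Gamma(A)$ is given by an integer combination of boxes lying in affine $\phi_0$-planes.*

**Proof.** (a) Let $f$ be a flat admissible cube and $w$ a normal field with compact support in its interior. In the special Lagrangian case take $w=J\nabla u$, for the standard structure of the chart and a compactly supported function $u$ on the cube. Then $(f+sw)-f$ is a cycle in $\mathcal C$, and it annihilates $\ker D$ by (1.2). Its velocity is
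$$\alpha\mapsto\int_f w\,\lrcorner\,d\alpha,$$
which equals $\pm\int_fu\,D\alpha$ in the special Lagrangian case.

If all these velocities vanish on $\alpha$, then $D\alpha=0$. In the special Lagrangian case this uses $\omega\wedge D\alpha=0$, together with the fact that a primitive $p$-form vanishing on all Lagrangian planes is zero. Now apply the Spanning Principle.

(b) Apply the Spanning Principle to boxes in $\phi_0$-planes with one side of variable length $s$. Their velocities all vanish on $\alpha$ only if $\alpha$ annihilates $G(\phi_0)$ at every point. ∎

The next lemma is where our geometries differ from Kähler geometry.

**LEMMA 1.5.** *Let $\alpha$ be a conservation law.*

- *In the special Lagrangian case, $\alpha=u\,\mathrm{Im}\,\Omega$ with $J\nabla u$ a Killing field.*
- *In the associative case, $\alpha=v\,\lrcorner*\phi$ with $v$ a Killing field.*
- *In the Cayley case, $\alpha$ is parallel.*

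*In particular, in the flat model $\alpha$ has polynomial coefficients of degree at most $2$.*

**Proof.** In the first case put $v=J\nabla u$. Since $\omega\wedge\mathrm{Im}\,\Omega=0$, we have $d\alpha=\pm\omega\wedge(v\,\lrcorner\,\mathrm{Im}\,\Omega)$. Hence $D\alpha=\pm\mathcal L_v\mathrm{Im}\,\Omega$. The complex antilinear part of $\nabla v$ is determined by the $(p-1,1)$ part of $\mathcal L_v\Omega$. For $p\ge3$ this bidegree differs from its conjugate, so the antilinear part vanishes. As $v$ also preserves $\omega$, it is Killing.

In the second case $d\alpha=\mathcal L_v(*\phi)$, and the stabilizer of $*\phi$ in $\mathfrak{gl}(7)$ is $\mathfrak g_2\subset\mathfrak{so}(7)$.

In the third case exterior multiplication $\Lambda^1\otimes\Lambda^4_7\to\Lambda^5$ is an isomorphism ([Fe], [S, Ch. 12]). So $d\alpha=0$ gives $\nabla\alpha=0$. ∎

The metric of $X$ is Ricci-flat, so $(X,\phi)$ is real analytic [DK]. The flat equation has no homogeneous cubic solutions. Therefore the derivatives of order $3-\nu$ of the equation $D\alpha=0$ can be solved for the third derivatives of $\alpha\in\Gamma(A)$. In analytic coordinates, the $2$-jet $y$ of a conservation law thus satisfies a system
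$$\partial_iy=M_i(x)\,y\tag{1.3}$$
with analytic matrices $M_i$. This has three consequences.

1. If $U$ is connected, $\mathcal K(U)$ is finite dimensional, and its elements are determined by their germs at a point.
2. A conservation law on a punctured ball extends over the puncture, since (1.3) makes $y$ bounded and then Lipschitz.
3. Formal power series solutions converge. Indeed, let $y_j$ and $M^{(l)}$ be the homogeneous parts of $y$ and of $\sum x_iM_i$. Then $jy_j=\sum_{l\ge1}M^{(l)}y_{j-l}$, so the $y_j$ grow at most geometrically.

**PROPOSITION 1.6.** *For each $x_0\in X$ there are an integer $m\ge2$ and a finite dimensional space $V$ of sections of $A$ near $x_0$ such that:*

(i) *each $m$-jet at $x_0$ of a section of $A$ is the jet of exactly one element of $V$;*

(ii) *if $\alpha\in V$ and the $(m-\nu)$-jet of $D\alpha$ at $x_0$ is zero, then $D\alpha\equiv0$.*

**Proof.** Let $R_j$ be the space of $j$-jets at $x_0$ of sections $\alpha$ of $A$ for which $D\alpha$ has zero $(j-\nu)$-jet. The kernel of $R_{j+1}\to R_j$ consists of homogeneous solutions of degree $j+1$ of the flat equation. It is therefore zero for $j\ge2$.

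The dimensions of the $R_j$ must then stabilize, so these maps are bijective for all $j\ge m$, say. Each element of $R_m$ is the jet of a formal solution, hence of a conservation law. Choose conservation laws whose jets form a basis of $R_m$, and add sections of $A$ so that (i) holds. Then (ii) holds as well. ∎

## 2. Atoms.

Fix $x_0$, a chart at $x_0$, and $m,V$ as in Proposition 1.6. For a space $A'$ of constant $p$-forms, let $\mathcal P_j(A')$ be the $A'$-valued polynomials of degree at most $j$. Put $V_0=\mathcal P_m(A)$, where $A$ refers to the flat model.

The **basic planes** are all the coordinate $p$-planes in the exceptional cases. In the special Lagrangian case there is a single basic plane,
$$\xi_0=Je_1\wedge e_2\wedge\dots\wedge e_p.$$
A **basic box** is a product of coordinate intervals in a translate of a basic plane, with either orientation. Write $|\alpha|_{x,r}=\sup_{B(x,r)}|\alpha|$.

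**DEFINITION 2.1.** A finite dimensional space of smooth $p$-forms on a ball, or on $\mathbf R^n$, is **regular of order $m$** if its elements satisfy
$$|\alpha|_{x,s}\le C(s/r)^m|\alpha|_{x,r},\qquad r|\nabla\alpha|_{x,r}\le C|\alpha|_{x,r},\qquad|\alpha_x|\le C\max_{\xi\text{ basic}}|\alpha_x(\xi)|\tag{2.1}$$
whenever $r\le s$ and $B(x,s)$ lies in the domain.

These conditions are unchanged by translations and dilations, and $V_0$ satisfies them on $\mathbf R^n$. So does $V$ on a small ball. To see this, note that for $x$ near $x_0$ the $m$-jet at $x$ still determines $\alpha\in V$. The Taylor remainder on $B(x,r)$, and $r$ times its gradient, are therefore at most $Cr\sum_{j\le m}r^j|\nabla^j\alpha(x)|$. Hence $|\alpha|_{x,r}$ is comparable to $\sum_{j\le m}r^j|\nabla^j\alpha(x)|$.

**LEMMA 2.2.** *For each regular space there is an integer $K_0$ with the following property. Every functional $\lambda$ with $|\lambda(\alpha)|\le r^p|\alpha|_{x,r}$ is given by a sum of at most $K_0$ basic boxes of size $r$ in $B(x,r)$. The integer $K_0$ depends only on $n$, the dimension of the space, and the constants in (2.1).*

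**Proof.** Assume $(x,r)=(0,1)$. Consider the evaluations $\alpha\mapsto\alpha_y(\xi)$ with $|y|\le\frac12$ and $\xi$ basic. By (2.1) their supremum is comparable to $|\alpha|_{0,1}$. Choose among them a basis $\epsilon_i$ of the dual space with maximal determinant. By Cramer's rule, $\max_i|\epsilon_i(\alpha)|\ge c|\alpha|_{0,1}$.

At the corresponding points and in the corresponding planes, place boxes with sides $\rho,\dots,\rho,s_i$, where $|s_i|\le\rho$. Their sum is a functional whose derivative in $s_i$ is $\rho^{p-1}(\epsilon_i+O(\rho))$. Fix $\rho$ small. By the inverse function theorem these functionals fill a ball about $0$ of a definite radius $c'$. Represent $\lambda/l$ for a fixed integer $l>1/c'$, and take $l$ copies. ∎

Fix one $K_0$ for both $V$ and $V_0$, and put $K=(2^n+1)K_0$. The rest of this section applies, with uniform constants, to $V_0$, to $V$, and to the rescalings of $V$.

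**DEFINITION 2.3.** A **block** at $x$ of radius $r$ is a sum of at most $K_0$ basic boxes of size $r$ in $B(x,r)$. An **atom** at $x$ of radius $r$ is a sum of at most $K$ cells of size $r$ in $B(x,r)$ which annihilates the given space of forms. In both cases $r^p$ is called the **content**.

The **cost** $\kappa(F)$ of $F\in\mathcal C$ is the infimum of the total content over all ways of writing $F$ as one block at the origin plus finitely many atoms.

If $F$ annihilates the space, the block is itself an atom. By Lemma 2.2, two blocks at the origin of radius at most $r$ add up to a block and an atom of radius $Cr$. Therefore
$$\kappa(F+F')\le C\big(\kappa(F)+\kappa(F')\big).\tag{2.2}$$

Put
$$\theta=\frac{p-1}{p+m}.$$

**LEMMA 2.4. (The Transport Lemma).** *Let $t\le\ell$ and $\mu\le\ell^p\le S$. Let $F$ be a sum of at most $\mu t^{-p}$ cells of size $t$ in $B(0,\ell)$. Suppose that for each $s\in[t,\ell]$ the union of these cells is covered by $Ss^{-p}$ balls of radius $s$. If the forms are defined on $B(0,C\ell)$, then*
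$$\kappa(F)\le C\,S^{1-\theta}\mu^\theta\log(2\ell/t),$$
*and the decomposition can be made inside $B(0,C\ell)$.*

**Proof.** Divide $[-\ell,\ell]^n$ dyadically until the side is between $t$ and $2t$. Sort the cells $f$ into the cubes according to the position of $f(0)$, and discard empty cubes. This gives a tree of sets of cells. Below the last level, continue the tree by halving each set, keeping the same cube, until single cells remain. Since $\mu\le\ell^p$, there are $O(\log(2\ell/t))$ levels.

For a node $Q$, let $s$ be the side of its cube and $x_Q$ the center. Let $\mu_Q$ be $t^p$ times the number of its cells, and $\lambda_Q$ the functional given by their sum. For $y$ within distance $Cs$ of $x_Q$, (2.1) gives
$$|\lambda_Q(\alpha)|\le C\mu_Q(1+s/r)^m|\alpha|_{y,r}.$$
By Lemma 2.2, $\lambda_Q$ is then given by a block $b_Q(y)$ at $y$ of radius
$$r_Q=C_1\max\big\{\mu_Q^{1/p},\ (\mu_Qs^m)^{1/(p+m)}\big\},$$
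where $C_1$ is a large constant. We use three kinds of atoms.

- At a leaf $Q$, the cell minus $b_Q(x_Q)$ is an atom of radius $Cr_Q$.
- Join $x_Q$ to the center of the parent by $O(1+s/r_Q)$ steps of length at most $r_Q$. For each step, $b_Q(y)-b_Q(y')$ is an atom of radius $2r_Q$.
- At a node $Q'$ with children $Q$, the chain $\sum_Qb_Q(x_{Q'})-b_{Q'}(x_{Q'})$ is an atom of radius $r_{Q'}$.

These atoms and the block of the root add up to $F$. The content charged to $Q$ is at most
$$C(r_Q^p+sr_Q^{p-1})\le C\big(\mu_Q+s^{p(1-\theta)}\mu_Q^\theta\big).$$
A dyadic level has at most $CSs^{-p}$ nodes. By Hölder's inequality it contributes at most $CS^{1-\theta}\mu^\theta$. On the remaining levels $\mu_Q\ge(s/2)^p$, so each contributes at most $C\mu$. ∎

Two special cases will be used often.

**COROLLARY 2.5.** (a) *A sum of at most $K'$ cells of size $r$ in $B(x,r)$ equals a block at $x$ plus atoms, all in $B(x,Cr)$, of total content at most $Cr^p$. Here $C$ depends on $K'$.*

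(b) *Let $t_k\to0$, and let $F_k$ be a sum of $O(t_k^{1-p})$ cells of size $O(t_k)$ in a fixed ball. Suppose these cells lie within $O(t_k)$ of boundedly many images of $I^p$ under maps with bounded Lipschitz constants. Then $\kappa(F_k)\to0$.*

## 3. The Flat Model.

In this section atoms and costs refer to $V_0$. For a current $Z$, let $|Z|_m$ be the supremum of $|Z(\alpha)|$ over all polynomial $p$-forms of degree at most $m$ with coefficients bounded by $1$. For $E\in\mathcal C$ put
$$\|E\|=\inf\{|Z|_m+\kappa(F):\ E=Z+F,\ \ Z,F\in\mathcal C,\ \ \partial Z=0\}.$$
By (2.2) this satisfies the triangle inequality up to a constant factor. Lemma 1.2 and Corollary 2.5(b) give:
$$\text{if cells }f_k\text{ of bounded size converge uniformly to }f,\text{ then }\|f_k-f\|\to0.\tag{3.1}$$

We recall the equation for graphs over a $\phi_0$-plane $P$ with orthonormal coordinates $z_1,\dots,z_p$ ([HL₂], [M]).

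In the special Lagrangian case put $\mathcal Jg=J\nabla g$ for real functions $g$ on $P$. The graph of $\mathcal Jg$ is Lagrangian, and it is special when $\mathrm{Im}\det(1+i\nabla^2g)=0$.

In the exceptional cases $G(\phi_0)$ is a submanifold of codimension $4$ in the Grassmannian. The linearized equation for $u:P\to P^\perp$ is the Dirac equation $\sum c_i\partial_iu=0$, where the maps $c_i:P^\perp\to\mathbf R^4$ satisfy $c_ic_j^*+c_jc_i^*=2\delta_{ij}$. Here put $\mathcal Jg=\sum c_i^*\partial_ig$ for $\mathbf R^4$-valued $g$.

In every case, when $\nabla^2g$ is small, the graph of $\mathcal Jg$ is a $\phi_0$-submanifold exactly when
$$\Delta g=\mathcal Q(\nabla^2g),\tag{3.2}$$
where $\mathcal Q$ is smooth and vanishes to second order at $0$.

**DEFINITION 3.1.** Consider a $\phi_0$-submanifold which is a $C^1$ graph over a compact convex domain in an affine $\phi_0$-plane. It is **stable** if it is a $C^1$ limit of $\phi_k$-graphs over the same domain, for every sequence of structures $\phi_k$ converging smoothly on compact sets to the flat one. (In the special Lagrangian case $\omega$ is kept fixed.)

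Let $\mathcal G\subset\mathcal C$ be the group generated by stable graphs. A chain $E$ is **removable** if $\|E-G_k\|\to0$ for some $G_k\in\mathcal G$.

Passing from $\phi_0$ to $\phi_k$ changes (3.2) by a small smooth function of $(z,\nabla g,\nabla^2g)$. By the implicit function theorem, a $C^{2,1/2}$ solution on a smooth convex domain gives a stable graph if its linearized Dirichlet problem is invertible. Taking $g=0$ on a ball and restricting, we see that flat $\phi_0$-boxes are stable.

The removable chains form a group, and this group is closed under limits for $\|\cdot\|$.

**THEOREM 3.2.** *Every $a\in\mathcal C$ which annihilates $V_0$ is removable.*

We first treat finite differences of cubes. Let $\tau_v$ be translation by $v$, and fix an integer $L>2+p/\theta$. Note that $L>m+p+2$.

**LEMMA 3.3. (The Stacking Lemma).** *Let $b=\Pi\times[0,e]$ be an admissible cube whose facet $\Pi$ lies in an affine $\phi_0$-plane $P$, with $e\perp P$. Let $v$ be an edge of $\Pi$, or a vector of the same length in $P$ normal to $\Pi$. Then $a=(\tau_v-1)^Lb$ is removable.*

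**Proof.** A fixed translation or dilation changes only the constants below. So we take $\Pi=[0,1]^{p-1}\times\{0\}\subset P$. Write $(\tau_v-1)^L=\sum_{j=0}^Lq_j\tau_{jv}$. There is a scalar or vector $e_*$ with $\mathcal J(z_pe_*)=e$.

Let $R$ be a large integer and $\sigma=R^{-L}$. Constants will be independent of $R$.

*Step 1: the linear solution.* Choose a cutoff $0\le\psi\le1$, compactly supported in the interior of $\Pi$, equal to $1$ on $\Pi_\sigma=[\sigma,1-\sigma]^{p-1}$, and with $|\nabla^i\psi|\le C_i\sigma^{-i}$. Let $f_0$ be the single layer potential
$$f_0(z',z_p)=-\frac{e_*}{(2\pi)^{p-1}}\int\exp\big(i\zeta\cdot z'-|\zeta||z_p|\big)\frac{\hat\psi(\zeta)}{2|\zeta|}\,d\zeta .$$
It is continuous, it is harmonic off $\Pi$, and $\partial_pf_0$ jumps by $\psi e_*$ across $\Pi$. On each closed half-space it is smooth, with $C^3$ norm at most $C\sigma^{-k}$ for an integer $k=k(p)$. For large $|z|$ we have $|\nabla^if_0|\le C_i|z|^{2-p-i}$, uniformly in $\sigma$.

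Let $\chi(z)=\chi_0(z/R)$ be a cutoff supported in $\{|z|<R\}$ and equal to $1$ on $\{|z|\le R/2\}$. Put
$$f=\chi\cdot(\tau_v-1)^Lf_0,\qquad U=\mathcal Jf.$$
Off the hyperplanes $\{z_p=0\}+jv$, the function $\Delta f$ is $O(\sigma)$ in $C^1$. The field $U$ is continuous except across the cubes $\Pi+jv$, where it jumps by $q_j\psi(z-jv)\,e$.

*Step 2: exact solutions.* Set
$$h=\sigma^{2k+1},\qquad t=R^2h\sigma.$$
The hyperplanes cut $P$ into two half-spaces and at most $L$ slabs of width one. In each piece choose a compact smooth convex domain $W\subset\{|z|\le CR\}$ which contains the part of the piece lying in $\{|z|\le R\}$. We can do this so that the local geometry of $\partial W$ is bounded independently of $R$. By the Schauder estimates and the maximum principle, the inverse of the Dirichlet Laplacian from $C^{1/2}(W)$ to $C^{2,1/2}(W)$ has norm at most $CR^2$.

On $W$ the function $hf$ has $C^3$ norm $O((h\sigma)^{1/2})$. It satisfies (3.2) up to an error which is $O(h\sigma)$ in $C^1$. Since $R^2(h\sigma)^{1/2}\to0$, the contraction principle gives a solution $hf+w$ of (3.2) with
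$$w|_{\partial W}=0,\qquad\|w\|_{C^{2,1/2}(W)}\le Ct,$$
and its linearized Dirichlet problem is invertible. So the graph of $u_W=hU+\mathcal Jw$ is stable. Define
$$G_0=\sum_W\big([\mathrm{graph}\,u_W]-[W]\big),\qquad G=\sum_{0\le i<1/h}\tau_{ihe}G_0\in\mathcal G.$$

*Step 3: the boundary.* Let $U^-$ denote boundary values from the side of smaller $z_p$. For $s\in I$ consider the *jump strips* and the *rim strips*
$$(z,s)\mapsto z+hU^-(z)+sh\,q_j\psi(z-jv)\,e,\qquad z\in\Pi+jv,$$
$$(z,s)\mapsto z+hU(z)+s\,\mathcal Jw(z),\qquad z\in\partial W.$$
They are admissible. Indeed, in the special Lagrangian case the canonical $1$-form of $T^*P$ pulls back on each strip to the closed form $h\,df$. This uses $dz_p=0$ on $\Pi+jv$ and $w=0$ on $\partial W$.

The rim strips join the boundary of the graph of $u_W$ to that of the graph of $hU|_W$. The jump strips close the gaps between the graphs of $hU$. Orient the jump strips by their parametrizations. With suitable orientations of $P$ and of the rim strips, $G_0$ minus the sum of all strips is a cycle. Now add the translates by $ihe$. The strips fall into three groups.

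(i) *Jump strips over $\Pi_\sigma+jv$.* For $q>0$ we have the identity of $1$-chains
$$\sum_{0\le i<1/h}[ih,(i+q)h]=\sum_{l=0}^{q-1}[lh,1+lh].$$
For $q<0$ the right side is replaced by $-\sum_{l=q}^{-1}[lh,1+lh]$. So these strips add up to $|q_j|$ cells of bounded size, taken with the sign of $q_j$, each converging uniformly to $\tau_{jv}b$ as $R\to\infty$. Let $a_R$ be the sum over $j$. Then $\|a_R-a\|\to0$ by (3.1), and $|a_R|_m\to|a|_m=0$.

(ii) *Jump strips over the collars $(\Pi\setminus\Pi_\sigma)+jv$.* These form a sum $F_1$ of $O(\sigma h^{-p})$ cells of size $Ch$.

(iii) *Rim strips.* These form a sum $F_2$ of $O(h^{-1}R^{p-1}t^{1-p})=O(R^{p+1}\sigma t^{-p})$ cells of size $Ct$.

The cells of $F_1$ lie within $Ch$ of the sets swept out by translating the graphs of $hU^-$ over $\Pi+jv$ along $[0,e]$. Those of $F_2$ lie within $Ct$ of the sets swept out in the same way by the graphs of $hU$ over $\partial W$. These sets are covered by $C(R/s)^p$ balls of radius $s$ for every $s\le CR$. Lemma 2.4, with $S=CR^p$, gives
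$$\kappa(F_1)+\kappa(F_2)\le CR^{p(1-\theta)}(R^{p+1}\sigma)^\theta\log R=CR^{p+\theta-L\theta}\log R\longrightarrow0.$$
Also $|F_1|_m+|F_2|_m\le CR^{m+p+1}\sigma\to0$.

*Step 4: the moments.* The chain $G-a_R-F_1-F_2$ is a cycle. So it remains to prove that $|G|_m\to0$.

Let $\alpha$ be a polynomial form of degree at most $m$ with bounded coefficients. Its translates by $ihe$ are of the same kind. Expand $G_0(\alpha)$ in powers of $u_W$ and $\nabla u_W$. There is no constant term. The terms of order at least two, and the linear terms in $w$, are $O(R^{m+p}t)$.

What remains is $h$ times a bounded number of integrals $\int_Pq\,\nabla^if$. Here $i\in\{1,2\}$, $q$ is a polynomial of degree at most $m$ with bounded coefficients, and derivatives are taken pointwise off the hyperplanes. Terms with a derivative on $\chi$ contribute $O(R^{m+p}\sigma)$ to such an integral. The other term is
$$\int q\chi\,(\tau_v-1)^L\nabla^if_0=\int\big((\tau_{-v}-1)^L(q\chi)\big)\,\nabla^if_0 .$$
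Since $L>m$, the first factor on the right is supported where $|z|$ is comparable to $R$, and it is $O(R^{m-L})$ there. So this term is also $O(R^{m+p}\sigma)$. Summing over the $1/h$ translates gives $|G|_m\le CR^{m+p+2-L}\to0$. ∎

**COROLLARY 3.4.** *If $b$ is a basic cube and $v$ is a coordinate vector as long as its side, then $(\tau_v-1)^{L+1}b$ is removable.*

**Proof.** In the special Lagrangian case, replacing any one edge $e$ of $b$ by $Je$ gives a $\phi_0$-plane up to sign. Each coordinate vector lies in one of these planes, so Lemma 3.3 applies.

In the exceptional cases any $p-1$ coordinate vectors lie in a coordinate $\phi_0$-plane. Suppose $v$ is parallel to an edge of $b$. Then either $b\in\mathcal G$, or Lemma 3.3 applies to a facet containing that edge. Otherwise
$$(\tau_v-1)b=\pm\partial(b\times[0,v])+\sum\pm b',$$
where each $b'$ is a basic cube having $v$ as an edge. Apply $(\tau_v-1)^L$. The first term becomes a cycle $Z$ with $|Z|_m=0$, and the others become removable. ∎

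**Proof of Theorem 3.2.** Put $N=nL$. Let $A'=A$ in the special Lagrangian case and $A'=\Lambda^p$ in the exceptional cases, so that $A'$ is dual to the span of the basic planes. In this proof $E_k\to E$ means that $\|E_k-E\|\to0$ and $E_k(\alpha)\to E(\alpha)$ for all $\alpha\in\mathcal P_N(\Lambda^p)$.

*Step 1: we may assume that $a$ annihilates $\mathcal P_N(A')$.* The polynomial kernel of $D$ is graded by degree. So Lemma 1.5 gives
$$\mathcal P_N(A)\cap\big(\mathcal P_m(\Lambda^p)+\ker D\big)=V_0.$$
Hence there is a functional on $\mathcal P_N(\Lambda^p)$ which agrees with $a$ on $\mathcal P_N(A)$ and vanishes on $\mathcal P_m(\Lambda^p)$ and on $\ker D$. By Lemma 1.4(a) it is given by a cycle $Z$, and $\|Z\|=0$. Replace $a$ by $a-Z$. In the exceptional cases, use Lemma 1.4(b) to subtract also an element of $\mathcal G$.

*Step 2: every cell $f$ is a limit of sums of affine cells.* We may assume $f$ has size $1$. Fix a small $t$ with $1/t$ an integer, and divide $I^p$ into $k^p$ equal cubes. By Rademacher's theorem, for large $k$ all but at most $tk^p$ of the resulting cells are within $t^2/k$ of an affine cell of size $1/k$.

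For such a cell apply Lemmas 1.2 and 2.4, translated and rescaled. The cell equals the affine cell, plus a cycle $Z$, plus a block and some atoms. Here $|Z(\alpha)|\le Ctk^{-p}\|\alpha\|_{C^1}$, and the total content is at most $Ck^{-p}t^\theta\log(2/t)$. Each remaining cell is a block plus atoms of total content at most $Ck^{-p}$, by Corollary 2.5(a).

Blocks are sums of affine cells, and everything lies in a fixed ball. Sum over the cubes and let $t\to0$.

*Step 3: every affine cell is a limit of chains $G+c$, where $c$ is a sum of basic boxes and $G\in\mathcal G$ annihilates $\mathcal P_N(A')$.* In the exceptional cases, approximate $x+\sum s_iw_i$ by $x+\sum\gamma_i(s_i)$, where $\gamma_i$ is a fine coordinate staircase along $w_i$. Then use (3.1), with $G=0$.

Consider the special Lagrangian case. By Corollary 2.5(b), an affine cell is a limit of sums of small cubes in its own plane, with any prescribed orthogonal edge directions. That plane is spanned by vectors $e^{i\varphi_j}u_j$, for some orthonormal basis $u_j$ of $\xi_0$. A plane of this form is special up to sign exactly when $\sum\varphi_j\in\frac\pi2+\pi\mathbf Z$.

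We pass to $\xi_0$ by changing one angle at a time. First give $\varphi_1$ a generic value, then set $\varphi_2,\dots,\varphi_p$ to zero in turn, and finally set $\varphi_1$ to zero. None of the new planes is special.

At each change, write the edge of a box which lies in $\mathbf Cu_j$ as $w'+w''$. Here $w'$ has the new direction, and $w''$ has the direction which makes the box special up to sign. Replace this edge by a fine staircase in these two directions. The resulting cell is admissible, and it is a sum of boxes parallel to the new plane and of elements of $\mathcal G$. The latter annihilate $\mathcal P_N(A)$. Now use (3.1), and at the end approximate by basic boxes.

*Step 4: reduction to basic boxes.* By Steps 1–3, $a$ is a limit of chains $G_k+c_k$, where the functionals $c_k$ on $\mathcal P_N(A')$ tend to zero. The space $\mathcal P_N(A')$ is regular of order $N$. By Lemma 2.2 we can cancel these functionals with boundedly many basic boxes whose size tends to zero. Their cost tends to zero.

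So it suffices to prove that a sum $c$ of basic boxes which annihilates $\mathcal P_N(A')$ is removable.

*Step 5: passage to a lattice.* Round the endpoints of the boxes to multiples of $1/k$, obtaining $c_k$. Then $\|c_k-c\|\to0$, and $c_k$ is $O(1/k)$ on $\mathcal P_N(A')$. Write
$$c_k=\sum_\xi g^\xi(\tau)\,b_\xi .$$
Here $b_\xi$ is the cube of side $1/k$ at the origin in the basic plane $\xi$, the $\tau_i$ are the coordinate translations by $1/k$, and each $g^\xi$ is a Laurent polynomial with integer coefficients.

Fix $g=g^\xi=\sum_xg(x)\tau^x$. The coefficient of $(\tau-1)^\gamma$ in its Taylor series is the integer $g_\gamma=\sum_xg(x)\binom x\gamma$. The polynomials $k^{-|\gamma|}\binom{ky}\gamma$ in $y$ have bounded coefficients. Averaging over translates of $b_\xi$ is an operator on polynomials of degree at most $N$ which tends to the identity. The bound on $c_k$ therefore gives
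$$g_\gamma=O(k^{p-1+|\gamma|}),\qquad|\gamma|\le N.\tag{3.3}$$

We remove these coefficients in order of increasing $|\gamma|$. In base $k$ we can write $g_\gamma=\sum_{j=0}^{|\gamma|}d_jk^j$, with integers $d_j=O(k^{p-1})$. Let $\pi_j$ be the product $(\tau-1)^\gamma$ with $j$ of its factors $\tau_i-1$ replaced by $\tau_i^k-1$. Then $\pi_j$ equals $k^j(\tau-1)^\gamma$ plus terms of higher order, and its coefficient of order $\gamma'$ is $O(k^{|\gamma'|})$. Subtracting $\sum d_j\pi_j$ kills $g_\gamma$, changes no other coefficient of order at most $|\gamma|$, and preserves (3.3).

In all, we have subtracted $O(k^{p-1})$ cubes of side $1/k$, at boundedly many positions in a fixed ball. Their cost tends to zero by Corollary 2.5(b).

The remaining Laurent polynomials vanish to order $nL+1$ at $\tau=1$. They therefore lie in the ideal of $\mathbf Z[\tau^{\pm1}]$ generated by the $(\tau_i-1)^{L+1}$. By Corollary 3.4 the remaining chain is removable. Hence so is $c$. ∎

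## 4. The Filling Theorem.

We return to the chart at $x_0$. Atoms now refer to $V$.

**PROPOSITION 4.1.** *There are $\delta>0$ and $C_0\ge1$ with the following property. If $a$ is an atom at $x$ of radius $r$ and $B(x,r)\subset B(0,\delta)$, then*
$$\partial a=\partial G+\sum_j\partial a_j .$$
*Here $G$ is a finite signed sum of pieces of $\phi$-submanifolds of total volume at most $C_0r^p$, and the $a_j$ are finitely many atoms of total content at most $\frac12r^p$. The pieces, and the balls of the $a_j$, lie in $B(x,C_0r)$.*

**Proof.** If not, for each large $k$ there is an atom at $x_k$ of radius $r_k$ for which the statement fails with $\delta=k^{-2}$ and $C_0=k$. Rescale $B(x_k,r_k)$ to $B(0,1)$. We obtain structures $\phi_k\to\phi_0$, spaces $V_k$ which are uniformly regular on $B(0,k)$, and atoms $a_k$ for $V_k$. Let $\kappa_k$ be the cost for $V_k$, using only balls in $B(0,k)$.

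*Limits.* By Proposition 1.6(i), an element of $V_k$ can be given any $m$-jet at the origin. If this jet is bounded, its Taylor remainder is $O(r_k)$ on compact sets, with all derivatives. Thus $V_k$ has a basis converging smoothly to a basis of $V_0$.

In the same way, by Proposition 1.6(ii), $DV_k$ has a basis $\beta_{k,i}$ with orthonormal $(m-\nu)$-jets. Along a subsequence it converges to independent polynomial forms $\beta_i$ of degree at most $m-\nu$. Put $\gamma_{k,i}=\mathcal H\beta_{k,i}$. Then $\gamma_{k,i}\to\gamma_i\in\mathcal P_m(\Lambda^p)$ and $D\gamma_i=\beta_i$. By (1.2), two cycles of $\mathcal C$ which agree on the $\gamma_{k,i}$ agree on $V_k$.

Finally, by the Arzelà–Ascoli theorem we may assume that the cells of $a_k$ converge uniformly. Their limit $a\in\mathcal C$ annihilates $V_0$.

*Correcting cycles.* Take the family $Y(s)$ of Lemma 1.4(a) for $\mathcal P_m(\Lambda^p)$. Its dilates have the same submersion property. By Corollary 2.5(a), after a small dilation we have $\kappa_k(Y(s))\le\epsilon_0$ for all large $k$, where $\epsilon_0>0$ is any prescribed constant.

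The $\gamma_i$ are independent modulo $\ker D$, so $s\mapsto(Y(s)(\gamma_i))_i$ is a submersion at $0$. Hence there is an $\epsilon_1>0$ such that, for large $k$, the image of $s\mapsto(Y(s)(\gamma_{k,i}))_i$ contains the ball of radius $\epsilon_1$ about $0$.

*The decomposition.* Let $\epsilon>0$. By Theorem 3.2,
$$a=G+Z+F,\qquad G\in\mathcal G,\quad\partial Z=0,\quad|Z|_m<\epsilon,$$
where $F$ is a block at the origin plus finitely many $V_0$-atoms, of total content less than $\epsilon$.

We claim that $\limsup\kappa_k(F)\le C\epsilon$, with $C$ independent of $\epsilon$. Each of these atoms defines a functional on $V_k$ which tends to zero. By Lemma 2.2 this functional is given by a block with the same center whose radius tends to zero. The atom minus that block annihilates $V_k$, so by Corollary 2.5(a) it is a sum of $V_k$-atoms of comparable content. The sum of the small blocks has cost tending to zero by Corollary 2.5(b). This proves the claim.

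By stability, the graphs in $G$ are $C^1$ limits of $\phi_k$-graphs. Let $G_k$ be the corresponding signed sum. Applying Lemma 1.2 to the cells of $a_k$ and $G_k$, we obtain
$$a_k=G_k+Z_k+F_k,$$
where $Z_k$ is a cycle, $Z_k(\gamma_{k,i})\to Z(\gamma_i)$, and $\limsup\kappa_k(F_k)\le C\epsilon$.

Choose $\epsilon_0$ small, and then $\epsilon$ small in terms of $\epsilon_0$ and $\epsilon_1$. For large $k$ there is an $s_k$ with $Y(s_k)=Z_k$ on $V_k$. Since $a_k$ and $G_k$ annihilate $V_k$, so does $F_k+Y(s_k)$. By (2.2) its cost is less than $\frac12$. It is therefore a sum of atoms in $B(0,k)$ of total content less than $\frac12$, and its boundary is $\partial a_k-\partial G_k$.

The pieces of $G_k$ have bounded total volume and lie in a fixed ball. For large $k$ this contradicts the choice of $a_k$. ∎

**PROPOSITION 4.2.** *The point $x_0$ is the center of an open coordinate ball $B$ with the following property. If $E$ is a sum of cells in $B$ and annihilates $\mathcal K(B)$, then $\partial E=\partial T$ for a $\phi$-chain $T$ supported in a larger coordinate ball.*

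**Proof.** Put $C_2=C_0/(1-2^{-1/p})$ and $r=\delta/C_2$. Let $B$ be the interior of $B(0,r)$.

First suppose $E$ is an atom at $0$ of radius $r$. Apply Proposition 4.1 to $E$, then to each new atom, and so on. To an atom at $x'$ of radius $r'$ attach the enlarged ball $B(x',C_2r')$. It contains the enlarged balls of the atoms produced from it, so the process stays in $B(0,\delta)$.

The atoms of generation $k$ have total content at most $2^{-k}r^p$. Hence their total mass tends to zero, and the pieces of $\phi$-submanifolds have total volume at most $2C_0r^p$. The signed sum $T$ of all the pieces therefore converges in mass, and $\partial T=\partial E$.

The unions of the enlarged balls of generation $k$ decrease to a compact set of Hausdorff $p$-measure zero. Outside this set the family of pieces is locally finite. Thus $T$ is a $\phi$-chain.

Now let $E$ be general. By Lemma 1.4(a) we may subtract a cycle and assume that $E$ annihilates $V$. Subdivide so that $E$ is a sum of $l$ cells of size $r$. Their functionals $\lambda_i$ on $V$ have sum zero, and they lie in the convex set of $\lambda$ with $|\lambda(\alpha)|\le r^p|\alpha|_{0,r}$.

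For each $\lambda$ in this set choose a block $b(\lambda)$ by Lemma 2.2, with $b(0)=0$. Modulo atoms at $0$ of radius $r$ we have $b(\lambda)+b(\lambda')\equiv b(\lambda+\lambda')$ whenever all three are defined. Hence
$$E\equiv\sum_ib(\lambda_i)\equiv l\sum_ib(\lambda_i/l)\equiv l\,b(0)=0.$$
So $E$ is a sum of atoms, and the first case applies. ∎

**THEOREM 4.3. (The Filling Theorem).** *Suppose $E\in\mathcal C$ annihilates $\mathcal K(X)$. Then there is a $\phi$-chain $T$ such that $T-E$ is the boundary of a compactly supported integral current in $X$.*

**Proof.** Exhaust $X$ by connected, relatively compact open sets containing the cells of $E$. Their spaces of conservation laws are finite dimensional and decrease. So one of them, $X'$, has $\mathcal K(X')=\mathcal K(X)$.

Cover $\overline{X'}$ by finitely many balls $B_i$ from Proposition 4.2, each meeting $X'$. By unique continuation, every conservation law on $\bigcup B_i$ extends to $X$. Subdivide $E$ as $\sum E_i$, with the cells of $E_i$ in $B_i$. This gives a vector $(E_i)\in\bigoplus_i\mathcal K(B_i)^*$ which annihilates the diagonal copy of $\mathcal K(X)$.

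We are free to add an admissible box in $B_i\cap B_j$ to $E_i$ and subtract it from $E_j$. Let one side of the box have variable length. The velocities of these moves all vanish on $(\alpha_i)$ exactly when $\alpha_i=\alpha_j$ on every overlap, that is, when $(\alpha_i)$ is diagonal. By the Spanning Principle, finitely many moves make each $E_i$ annihilate $\mathcal K(B_i)$.

Proposition 4.2 now gives $\phi$-chains $T_i$ with $\partial T_i=\partial E_i$. Each $T_i-E_i$ is an integral cycle in a coordinate ball, so it bounds. Put $T=\sum T_i$. ∎

## 5. The Hodge Question.

**THEOREM 5.1.** *Suppose $X$ is compact and $c\in H_p(X,\mathbf Z)$. Then $c$ contains a closed $\phi$-chain if and only if its harmonic representative is of type $\Lambda(\phi)$.*

*In the special Lagrangian case this holds exactly when $c\cap[\omega]=0$ and $\int_c\mathrm{Im}\,\Omega=0$. If the holonomy is all of $G_2$ or $\mathrm{Spin}_7$, it holds for every $c$.*

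**Proof.** If a class contains a current of type $\Lambda(\phi)$, then its harmonic representative is of that type [HL₃, Prop. 8.6]. If the harmonic representative is of type $\Lambda(\phi)$, then $c$ annihilates every closed form which vanishes on $G(\phi)$.

In the exceptional cases these closed forms are the elements of $\mathcal K(X)$. Represent $c$ by a Lipschitz cycle and apply Theorem 4.3. Killing fields on a compact Ricci-flat manifold are parallel. So Lemma 1.5 gives $\mathcal K(X)=0$ when the holonomy is all of $G_2$ or $\mathrm{Spin}_7$, and then Theorem 4.3 applies to every class.

In the special Lagrangian case these closed forms include $\mathrm{Im}\,\Omega$, and $\omega\wedge\gamma$ for every closed $\gamma$. Thus $c\cap[\omega]=0$ and $\int_c\mathrm{Im}\,\Omega=0$. Now assume only these two conditions. By Lemma 5.3 below, $c$ contains a cycle $E\in\mathcal C$.

If $u\,\mathrm{Im}\,\Omega\in\mathcal K(X)$, then $J\nabla u$ is parallel and vanishes at a maximum of $u$. So $u$ is constant. Hence $E$ annihilates $\mathcal K(X)$, and Theorem 4.3 applies. ∎

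**REMARK 5.2.** The hypothesis $p\ge3$ is necessary. For $p=2$, special Lagrangian planes are the complex lines of another complex structure, so closed $\phi$-chains are holomorphic chains [Al]. A K3 surface whose Picard group is generated by a class of square $-4$ contains no curves. No nonzero multiple of that class is represented.

### Appendix: Lagrangian Representatives.

Statements of the following kind are due to Schoen and Wolfson [SW] for $p=2$, and to Wolfson when $[\omega]$ is integral; see the account in [Li]. We need an arbitrary Kähler class.

**LEMMA 5.3.** *Let $(X,\omega)$ be a compact Kähler manifold of complex dimension $p$. If $c\in H_p(X,\mathbf Z)$ and $c\cap[\omega]=0$ in real homology, then $c$ contains a finite sum of admissible cells.*

**Proof.** Write $[\omega]=\sum a_i\eta_i$, with integral classes $\eta_i$ and real numbers $a_i$ independent over $\mathbf Q$. Then each $c\cap\eta_i$ vanishes rationally. For a positive integer $q$, let $\pi:Y_q\to X$ be the principal torus bundle with Chern classes $q\eta_i$, and let $\mathbf T$ be its fiber. The form $\pi^*\omega$ is exact.

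We first lift $c$ to some $Y_q$. Since $X$ is formal [DGMS], the real cohomology of $Y_1$ is computed by $H^*(X,\mathbf R)\otimes\Lambda(y_i)$ with $dy_i=\eta_i$. So the kernel of $\pi^*$ is the ideal generated by the $\eta_i$. The class $c$ annihilates this ideal, and hence lifts over $\mathbf R$. Its image in the relative group $H_p(X,Y_1;\mathbf Z)$ of the map $\pi$ is therefore torsion.

The groups $H_*(X,Y_q;\mathbf Z)$ are computed by a spectral sequence with terms $H_i(X,H_j(\mathbf T))$, $j\ge1$. The fiberwise power map $Y_q\to Y_{ql}$ acts on these terms by $l^j$. In the direct limit all terms are rational vector spaces, so the limit of the relative groups has no torsion. Thus $c$ lifts to $H_p(Y_q,\mathbf Z)$ for some $q$.

Write $\pi^*\omega=d\zeta$ on $Y_q$, and take a smooth triangulation of small mesh $\epsilon$. We modify $\pi$ on the $p$-skeleton. To the image of each oriented edge $e$ append a loop of length $O(\sqrt\epsilon)$ which bounds a small disk of symplectic area $-\int_e\zeta$.

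By Stokes' theorem, the new boundary of each triangle bounds a small disk of symplectic area zero. In a Darboux chart it therefore lifts to a closed loop in $\mathbf H^p$, and the Extension Theorem fills it admissibly. For $3\le j\le p$, the boundary of a $j$-simplex is simply connected, so the lifts of its faces can be matched. The Extension Theorem then applies again.

All simplices have images of diameter $O(\sqrt\epsilon)$. So for small $\epsilon$ each step takes place in one chart of a fixed finite Darboux atlas, and the new map is homotopic to $\pi$. It carries a simplicial lift of $c$ to the required cycle. ∎

## 6. Cycles with Small Support and Boundaries.

**THEOREM 6.1.** *Every nonempty open subset of $X$ contains the support of a nonzero closed $\phi$-chain which is not a locally finite integer combination of $\phi$-cycles.*

**Proof.** Let $B$ be an open coordinate ball in the given set. Flat boxes are stable, so rescaling shows that $B$ contains a small compact disk $M$ in a $\phi$-submanifold. Let $x$ be an interior point of $M$. Push $M$ off $x$ by a diffeomorphism supported near $x$, Hamiltonian in the special Lagrangian case. Call the result $E$.

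The chain $E-[M]\in\mathcal C$ is a cycle in $B$. By (1.2), $E$ annihilates $\mathcal K(B)$, and this space equals $\mathcal K(B\setminus\{x\})$. Theorem 4.3, applied to the manifold $B\setminus\{x\}$, gives a $\phi$-chain $T'$ with $\partial T'=\partial[M]$ whose support misses $x$. Then $T=[M]-T'$ is a closed $\phi$-chain with compact support in $B$, and it equals $[M]$ near $x$.

Suppose $T=T_1-T_2$ for $\phi$-cycles $T_1,T_2$. The current $T_1+T_2$ is calibrated. By Almgren's theorem [A], outside a closed set of dimension at most $p-2$ its support is a $\phi$-submanifold. Let $N_i$ be the components.

The constancy theorem gives $T=\sum n_i[N_i]$. Each $[N_i]$ is closed, because its boundary is a locally flat $(p-1)$-chain supported in a set of $(p-1)$-measure zero. If $n_i\ne0$, then $N_i\subset\mathrm{supp}\,T\subset B$. Since $\phi$ is exact on $B$, we get $\mathrm{vol}(N_i)=[N_i](\phi)=0$. This is a contradiction. ∎

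**THEOREM 6.2.** *Let $\Gamma\subset\mathbf R^n$ be a closed oriented submanifold of dimension $p-1$. In the special Lagrangian case assume that the Liouville form is exact on $\Gamma$. Then $\Gamma$ bounds a $\phi$-chain if and only if $\int_\Gamma\eta=0$ for every smooth form $\eta$ such that $d\eta$ vanishes on $G(\phi)$.*

**Proof.** Necessity is Stokes' theorem.

For sufficiency, we first write $\Gamma=\partial E$ with $E\in\mathcal C$. In the exceptional cases take a cone. In the special Lagrangian case $\Gamma$ lifts to $\mathbf H^p$, and the Extension Theorem extends the lift over the cone on a triangulation of $\Gamma$.

Let $\alpha\in\mathcal K(\mathbf R^n)$. By (1.1), $\alpha=d\eta+\omega\wedge\gamma$, with the last term absent in the exceptional cases. Then $d\eta$ vanishes on $G(\phi)$, so $E(\alpha)=\int_\Gamma\eta=0$. Apply Theorem 4.3. ∎

By Lemma 1.5, only finitely many of these moment conditions are independent.
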